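\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{\bf\Large Hardy--Littlewood Maximal Operator and Duality\\
on Concave Banach Function Spaces
\footnotetext{\hspace{-0.35cm}2020 \emph{Mathematics Subject Classification}.
Primary 42B25; Secondary 46E30, 46B42, 60G42, 42B20.
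\endgraf\emph{Key words and phrases}. Hardy--Littlewood maximal operator,
Banach function space, associate space, lower estimate, Doob's inequality,
UMD property.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-0.8cm}

\begin{center}
\begin{minipage}{13cm}
{\small{\bf Abstract}\quad
Let $q\in[1,\infty)$, let $X$ be a Banach function space on $\R^d$ with a lower
$q$-estimate (for instance, a $q$-concave one), and let $X'$ be its associate space.
We prove that, if the Hardy--Littlewood maximal operator $M$ is bounded on $X$,
then it is bounded on $X'$. This settles a duality conjecture of Nieraeth.
To this end, we split the adjoint of a linearized maximal operator into generations
and show that their norms decay exponentially. The proof gives
$\|M\|_{X'\to X'}\lesssim\|M\|_{X\to X}^q$, where the exponent $q$ is optimal for any
$q\in(1,\infty)$, and it applies to Doob's maximal operator of an arbitrary filtration.
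We also show that a Banach function space has the UMD property if and only if it has
finite cotype and the Hardy--Littlewood property. As applications, we derive
vector-valued maximal inequalities and bounds for singular integrals from the
boundedness of $M$ on $X$ alone, a duality theorem for the strong maximal operator,
and the dual Doob and Stein inequalities.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}\label{sec:intro}

The Hardy--Littlewood maximal operator on $\R^d$ is given by
\begin{equation}\label{eq-M}
Mf(x):=\sup_{Q\ni x}\frac1{|Q|}\int_Q|f(y)|\,dy,
\end{equation}
where $Q$ runs over all cubes $a+[0,\ell)^d$. For $p\in(1,\infty)$, Muckenhoupt
\cite{mu72} identified the weights $w$ for which $M$ is bounded on $L^p(w)$ as the
$A_p$ weights. Since $w\in A_p$ if and only if $w^{1-p'}\in A_{p'}$, his theorem has a
consequence in which no weight condition appears: $M$ is bounded on $L^p(w)$ if and
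only if it is bounded on the dual space. The purpose of this article is to prove this
symmetry for general function spaces, where no explicit condition like $A_p$ is available.

We start with the spaces under consideration. Throughout, $(\Omega,\mu)$ is a non-zero
$\sigma$-finite measure space.

\begin{definition}\label{def-bfs}
A Banach space $X$ of measurable functions on $\Omega$ is called a
\emph{Banach function space} if it has the following three properties.
\begin{itemize}
\item[(a)] If $f\in X$ and $|g|\le|f|$, then $g\in X$ and $\|g\|_X\le\|f\|_X$.
\item[(b)] Any set of positive measure has a subset $E$ of positive measure with $\one_E\in X$.
\item[(c)] If $0\le f_n\uparrow f$ and $\sup_n\|f_n\|_X<\infty$, then $f\in X$ and
$\|f\|_X=\sup_n\|f_n\|_X$.
\end{itemize}
Its \emph{associate space} $X'$ consists of all $g$ such that
$$
\|g\|_{X'}:=\sup_{\|f\|_X\le1}\int_\Omega|fg|\,d\mu<\infty.
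$$
For $q\in[1,\infty)$, we say that $X$ has a \emph{lower $q$-estimate} with constant
$\kappa\in[1,\infty)$ if, for any finitely many disjointly supported $f_i\in X$,
\begin{equation}\label{eq-lower}
\left(\sum_i\|f_i\|_X^q\right)^{\frac1q}\le\kappa\left\|\sum_if_i\right\|_X.
\end{equation}
An \emph{upper $r$-estimate} is the reverse inequality
$\|\sum_if_i\|_X\le\kappa(\sum_i\|f_i\|_X^r)^{1/r}$ for such $f_i$.
\end{definition}

Recall that $X'$ is again a Banach function space, that $X''=X$ with equal norms, and that
$X$ contains a strictly positive function (see \cite{ln24a}). Any $q$-concave space has a
lower $q$-estimate and any $r$-convex space has an upper $r$-estimate
(see \cite[Section 1.f]{lt79}).

The boundedness of $M$ on \emph{both} $X$ and $X'$ is the usual entry point to harmonic
analysis on $X$. It is the hypothesis of Rubio de Francia extrapolation \cite{cmp11} and is
equivalent to the uniform boundedness of sparse operators \cite{ln24b}. For spaces with
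non-trivial convexity and concavity, Rutsky \cite{ru14} proved that it is also equivalent to
the boundedness of all Calder\'on--Zygmund operators. The condition on $X'$ is often the
harder one to verify, and the example $X=L^\infty$ shows that it is not automatic.

Let us review what is known about removing it. For rearrangement invariant spaces, the
question reduces to Boyd indices. Diening \cite{di05} proved that, if $1<p_-\le p_+<\infty$,
then $M$ is bounded on the variable Lebesgue space $L^{p(\cdot)}$ if and only if it is
bounded on $L^{p'(\cdot)}$. This was extended to weighted variable Lebesgue spaces, under an
additional $A_\infty$ assumption, by Lerner \cite{le17}, and to spaces of homogeneous type by
Karlovich \cite{ka20}. These proofs use the particular form of the norm. For a general $X$ on
which $M$ is bounded, Lerner characterized the boundedness of $M$ on $X'$ by the
Fefferman--Stein inequality for the sharp maximal function \cite{le10} and by a lower bound
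for local maximal operators \cite{le24}; the latter is the earlier result closest to ours.
Nieraeth \cite{ni24} conjectured that the geometry of $X$ suffices:
\begin{quote}
\emph{If $X$ is $r$-convex and $s$-concave for some $1<r\le s<\infty$, then $M$ is bounded
on $X$ if and only if it is bounded on $X'$.}
\end{quote}
We refer to \cite{ni24} for partial results. We know of no earlier proof of this conjecture,
although the account above rests on work that predates 2026 and we cannot exclude a recent
independent one.

Our first main result proves the conjecture in a one-sided and quantitative form.

\begin{theorem}\label{thm-main}
Let $q\in[1,\infty)$, and let $X$ be a Banach function space on $\R^d$ having a lower
$q$-estimate with constant $\kappa$. If $M$ is bounded on $X$, then $M$ is bounded on $X'$ and
\begin{equation}\label{eq-main}
\|M\|_{X'\to X'}\le64\cdot12^d\,q^2\left(\kappa\|M\|_{X\to X}\right)^q.
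\end{equation}
Moreover, for any $q\in(1,\infty)$, the exponent $q$ of $\|M\|_{X\to X}$ in \eqref{eq-main}
is optimal.
\end{theorem}

\begin{corollary}\label{cor-main}
Let $r,q\in(1,\infty)$, and let $X$ be a Banach function space on $\R^d$ having an upper
$r$-estimate and a lower $q$-estimate. Then $M$ is bounded on $X$ if and only if it is bounded
on $X'$. In particular, this holds if $X$ is $r$-convex and $q$-concave.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(i)] The method is adapted from the recent work of Yang, Yuan, and Zhang \cite{yyz26} on
weights for the maximal operator on rooted $k$-ary trees. They apply the maximal inequality
separately to the restrictions of a function to the levels of the tree and add up the results,
which gives a summability estimate for directional averages. A semigroup property then turns
summability into exponential decay, as in Datko's theorem \cite{da70}. In our setting there is
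no semigroup of averages, and the levels have to be built from the function. We attach to $f$ a
decreasing sequence $\{v_i\}_i$ of \emph{generations} and bound each $v_i$ by two different
maximal functions. The first bound gives summability. The second shows that every tail of the
series is controlled by its first term, and so replaces the semigroup property
(see Lemma \ref{lem-generations}).
\item[(ii)] Any weighted variable Lebesgue space with $p_+<\infty$ has a lower $p_+$-estimate
with constant $1$. Hence Corollary \ref{cor-main} contains the duality theorems of
\cite{di05,le17}, with no additional assumption on the weight.
\item[(iii)] The lower estimate in Theorem \ref{thm-main} cannot be replaced by reflexivity
(see Example \ref{exam-reflexive}).
\end{itemize}
\end{remark}

Theorem \ref{thm-main} is a consequence of a martingale inequality. A \emph{filtration} is an
increasing sequence $\F=\{\F_n\}_{n\in\Z}$ of $\sigma$-algebras of measurable subsets of
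$\Omega$, on each of which $\mu$ is $\sigma$-finite. Let $\E_n$ be the conditional expectation
with respect to $\F_n$. \emph{Doob's maximal operator} is
$$
M_\F f:=\sup_{n}\E_n|f|.
$$
No regularity of the filtration is assumed in the next theorem.

\begin{theorem}\label{thm-doob}
Let $q\in[1,\infty)$, let $X$ be a Banach function space on $\Omega$ having a lower
$q$-estimate with constant $\kappa$, and let $\F$ be a filtration. If $M_\F$ is bounded on $X$,
then
\begin{equation}\label{eq-doob}
\|M_\F\|_{X'\to X'}\le64\,q^2\left(\kappa\|M_\F\|_{X\to X}\right)^q.
\end{equation}
\end{theorem}

This generality has a consequence in the geometry of Banach spaces. Let $Y$ be a Banach function
space on a $\sigma$-finite measure space $(S,\nu)$ and let $p\in(1,\infty)$. We write $L^p[Y]$
for the Banach function space on $\R\times S$ with the norm
$$
\|f\|_{L^p[Y]}:=\left[\int_\R\|f(x,\cdot)\|_Y^p\,dx\right]^{\frac1p},
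$$
and we let $M$ act in the first variable. If $Y$ has finite cotype, then $L^p[Y]$ is the Bochner
space $L^p(\R;Y)$, and the boundedness of $M$ on it is the \emph{Hardy--Littlewood property} of
$Y$ studied in \cite{gmt93}. Bourgain \cite{bo84} and Rubio de Francia \cite{rf86} proved that
$Y$ has the UMD property (unconditionality of martingale differences) if and only if both $Y$
and its dual have the Hardy--Littlewood property. We show that the condition on the dual may be
replaced by finite cotype of $Y$.

\begin{theorem}\label{thm-umd}
Let $Y$ be a Banach function space and $p\in(1,\infty)$. The following are equivalent.
\begin{itemize}
\item[{\rm(i)}] $Y$ has the UMD property.
\item[{\rm(ii)}] $Y$ has finite cotype and $M$ is bounded on $L^p[Y]$.
\item[{\rm(iii)}] $Y$ has a lower $q$-estimate for some $q\in[1,\infty)$ and $M$ is bounded on
$L^p[Y]$.
\end{itemize}
\end{theorem}

The article has four further sections.

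Section \ref{sec:sparse} collects the facts on stopping times that we need, including the
sparse domination of $M_\F$ (see Lemma \ref{lem-principal}).

In Section \ref{sec:duality}, we construct the generations and prove their exponential decay
(see Proposition \ref{prop-decay}). We then deduce Theorems \ref{thm-doob} and \ref{thm-main}
and Corollary \ref{cor-main}.

Section \ref{sec:umd} contains the proof of Theorem \ref{thm-umd}.

Section \ref{sec:app} gives applications to vector-valued inequalities and singular integrals
(see Theorem \ref{thm-cz}), to the strong maximal operator (see Theorem \ref{thm-strong}), and
to martingale inequalities (see Theorem \ref{thm-stein}).

Finally, we fix some notation. We put $\Z_+:=\{0,1,2,\ldots\}$ and $p':=p/(p-1)$. The symbol
$\one_E$ stands for the characteristic function of $E$. Relations between functions or sets are
understood up to null sets, and $\|f\|_X:=\infty$ if $f\notin X$. We write $A\lesssim B$ if
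$A\le CB$ with a constant $C$ whose dependence is indicated in the context.

\section{Sparse Sequences of Stopping Times}\label{sec:sparse}

In this section, we fix a finite filtration $\F_0\subset\cdots\subset\F_N$ and write
$M_\F f:=\max_{0\le n\le N}\E_n|f|$. The material is standard (see, for instance,
\cite{tt13}), and we include it in the exact form used later.

A \emph{stopping time} is a map $\tau:\Omega\to\{0,\ldots,N\}\cup\{\infty\}$ such that
$\{\tau=n\}\in\F_n$ for any $n\le N$. We call a function $\phi$ \emph{$\tau$-measurable} if
$\phi\one_{\{\tau=n\}}$ is $\F_n$-measurable for any $n\le N$, and we use the same term for
sets. If $\sigma\le\tau$ are stopping times, then any $\sigma$-measurable function is
$\tau$-measurable. For measurable $h\ge0$, let
$$
\E_\tau h:=\sum_{n=0}^N\one_{\{\tau=n\}}\E_nh.
$$
This function is $\tau$-measurable and vanishes on $\{\tau=\infty\}$. Arguing on each set
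$\{\tau=n\}$, we see that, for any measurable $g,h\ge0$ and any $\tau$-measurable $\phi\ge0$,
\begin{equation}\label{eq-rules}
\E_\tau h\le M_\F h,\qquad\E_\tau(\phi h)=\phi\,\E_\tau h,
\end{equation}
and
\begin{equation}\label{eq-symmetric}
\int_\Omega g\,\E_\tau h\,d\mu=\int_\Omega h\,\E_\tau g\,d\mu,\qquad
\int_\Omega\phi\,\E_\tau h\,d\mu=\int_{\{\tau<\infty\}}\phi h\,d\mu.
\end{equation}

\begin{definition}\label{def-sparse}
Let $\eta\in(0,1]$, and let $\tau_0\le\cdots\le\tau_N\le\tau_{N+1}\equiv\infty$ be stopping
times. For any $j\in\{0,\ldots,N\}$, put
$$
G_j:=\{\tau_j<\infty,\ \tau_{j+1}=\infty\}.
$$
These sets are pairwise disjoint. The sequence $\{\tau_j\}_j$ is said to be
\emph{$\eta$-sparse} if, for any $j\le N$,
\begin{equation}\label{eq-sparse}
\E_{\tau_j}\one_{G_j}\ge\eta\quad\text{on }\{\tau_j<\infty\}.
\end{equation}
\end{definition}

The next lemma linearizes the maximal operator along a sparse sequence.

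\begin{lemma}\label{lem-principal}
Let $\lambda\in(1,\infty)$, and let $g\ge0$ be bounded and measurable. Then there exists a
$(1-\frac1\lambda)$-sparse sequence $\{\tau_j\}_j$ such that
\begin{equation}\label{eq-principal}
M_\F g\le\lambda\sum_{j=0}^N\one_{G_j}\E_{\tau_j}g.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau_0:=0$. Given $\tau_j$, put $g_j:=\E_{\tau_j}g$ and
$$
\tau_{j+1}:=\min\left\{n\le N:\ n>\tau_j,\ \E_ng>\lambda g_j\right\},
$$
where $\min\emptyset:=\infty$. These are stopping times with $\tau_j\ge j$. Hence
$\tau_{N+1}\equiv\infty$ and the sets $G_j$ form a partition of $\Omega$. At a point of $G_j$,
we have $g_0\le\cdots\le g_j$, and any $n\le N$ satisfies $\tau_l\le n<\tau_{l+1}$ for some
$l\le j$. Thus $\E_ng\le\lambda g_l\le\lambda g_j$ there, which is \eqref{eq-principal}.

To check \eqref{eq-sparse}, fix $j\le N$ and let $P:=\{\tau_{j+1}<\infty\}$. On the set
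$\{\tau_j=m,\ \E_mg=0\}\in\F_m$, the function $g$ vanishes, and hence so does $\E_ng$ for any
$n\ge m$. Therefore $g_j>0$ on $P$. Let $\phi:=1/g_j$ where $g_j>0$ and $\phi:=0$ elsewhere.
Then $\phi$ is $\tau_j$-measurable and $\lambda\one_P\le\phi g_{j+1}$. For any
$\tau_j$-measurable set $A\subset\{\tau_j<\infty\}$, the function $\phi\one_A$ is also
$\tau_{j+1}$-measurable. So \eqref{eq-symmetric} gives
$$
\lambda\int_A\E_{\tau_j}\one_P\,d\mu=\lambda\mu(A\cap P)\le\int_A\phi g_{j+1}\,d\mu
\le\int_A\phi g\,d\mu=\int_A\phi g_j\,d\mu\le\mu(A).
$$
By $\sigma$-finiteness, $\E_{\tau_j}\one_P\le1/\lambda$. Since
$\one_{G_j}=\one_{\{\tau_j<\infty\}}-\one_P$, we obtain \eqref{eq-sparse} with
$\eta=1-1/\lambda$. Lemma \ref{lem-principal} is proved.
\end{proof}

\section{Generations and Duality Theorems}\label{sec:duality}

In this section, we prove the duality theorems. The martingale case is treated in Subsection
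\ref{sub-doob} and the Euclidean case in Subsection \ref{sub-main}.

\subsection{Proof of Theorem \ref{thm-doob}}\label{sub-doob}

We begin with a lemma on sequences. Its first conclusion is the argument of
\cite[Lemma 3.3]{yyz26}. The second one is what produces the optimal exponent.

\begin{lemma}\label{lem-datko}
Let $q,A\in[1,\infty)$, and let $\{b_i\}_{i\in\Z_+}\subset[0,\infty)$ satisfy
$$
\Phi_n:=\sum_{i\ge n}b_i^q\le Ab_n^q\quad\text{for any }n\in\Z_+.
$$
Then $\Phi_n\le(1-\frac1A)^n\Phi_0$ for any $n\in\Z_+$, and
\begin{equation}\label{eq-datko}
\sum_{i\in\Z_+}b_i\le4qA^{1-\frac1q}\Phi_0^{\frac1q}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Phi_{n+1}=\Phi_n-b_n^q\le(1-\frac1A)\Phi_n$, which gives the first claim. Choose an
integer $L$ with $qA\le L\le2qA$. Then $\Phi_{mL}\le e^{-mq}\Phi_0$ for any $m\in\Z_+$. By
H\"older's inequality on blocks of length $L$,
$$
\sum_{i\in\Z_+}b_i\le\sum_{m\in\Z_+}L^{1-\frac1q}\Phi_{mL}^{\frac1q}
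\le(2qA)^{1-\frac1q}\Phi_0^{\frac1q}\sum_{m\in\Z_+}e^{-m}.
$$
The last sum is less than $2$, and \eqref{eq-datko} follows.
\end{proof}

We next define the generations. Keep the finite filtration of Section \ref{sec:sparse}. Fix an
$\eta$-sparse sequence $\{\tau_j\}_j$ and a measurable $f\ge0$ with $M_\F f<\infty$ almost
everywhere. For any $j\in\{0,\ldots,N\}$, let
\begin{equation}\label{eq-aj}
a_j:=\E_{\tau_j}\left(f\one_{G_j}\right).
\end{equation}
In view of \eqref{eq-principal} and \eqref{eq-symmetric}, our task is to estimate $\sum_ja_j$.
We sort the terms first by size and then by order of appearance, a device familiar from
estimates for sparse operators (compare \cite{dlr16}). For any $k\in\Z$ and $i\in\Z_+$, let
$$
H_{j,k}:=\left\{2^k\le a_j<2^{k+1}\right\},\qquad
\mathcal N_k:=\sum_{j=0}^N\one_{H_{j,k}},
$$
and
$$
D_{i,j,k}:=H_{j,k}\cap\left\{\sum_{l<j}\one_{H_{l,k}}=i\right\}.
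$$
Thus $x\in D_{i,j,k}$ means that $a_j(x)$ is the $(i+1)$-th term of the sequence
$a_0(x),\ldots,a_N(x)$ lying in $[2^k,2^{k+1})$. These sets have the following properties.
\begin{itemize}
\item[(D1)] $D_{i,j,k}$ is $\tau_j$-measurable and is contained in $\{\tau_j<\infty\}$. Indeed,
$a_l$ is $\tau_j$-measurable for any $l\le j$, and $a_j$ vanishes on $\{\tau_j=\infty\}$.
\item[(D2)] $\bigcup_jD_{i,j,k}=\{\mathcal N_k>i\}$.
\item[(D3)] The sets $G_j\cap D_{i,j,k}$, indexed by all triples $(i,j,k)$, are pairwise
disjoint. Indeed, a point of such a set determines $j$, then $k$, and then $i$.
\end{itemize}
The \emph{$i$-th generation} of $f$ is the function
\begin{equation}\label{eq-vi}
v_i:=\sup_{k\in\Z}2^k\one_{\{\mathcal N_k>i\}}=\sup_{j,k}2^k\one_{D_{i,j,k}},
\end{equation}
where the equality follows from (D2). Clearly,
$M_\F f\ge v_0\ge v_1\ge\cdots$, and $v_i=0$ for $i>N$.

The following pointwise lemma is the heart of the proof.

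\begin{lemma}\label{lem-generations}
With the above notation,
\begin{equation}\label{eq-sum-aj}
\sum_{j=0}^Na_j\le4\sum_{i=0}^Nv_i.
\end{equation}
Moreover, there exist two sequences $\{f_i\}_{i=0}^N$ and $\{h_i\}_{i=0}^N$, each consisting of
non-negative disjointly supported functions, such that
\begin{itemize}
\item[{\rm(i)}] $v_i\le M_\F f_i$ for any $i$, and $\sum_if_i\le f$;
\item[{\rm(ii)}] $v_i\le\eta^{-1}M_\F h_i$ for any $i$, and $\sum_{i\ge n}h_i\le v_n$ for any $n$.
\end{itemize}
\end{lemma}

\begin{proof}
A sum of distinct powers of $2$ is at most twice its largest term. Hence
$$
\sum_{j=0}^Na_j\le\sum_{k\in\Z}2^{k+1}\mathcal N_k
=2\sum_{i=0}^N\sum_{k\in\Z}2^k\one_{\{\mathcal N_k>i\}}\le4\sum_{i=0}^Nv_i,
$$
which is \eqref{eq-sum-aj}. Define
$$
f_i:=\sum_{j,k}f\one_{G_j\cap D_{i,j,k}}\quad\text{and}\quad
h_i:=\sum_{j,k}2^k\one_{G_j\cap D_{i,j,k}}.
$$
By (D3), both sequences are disjointly supported and $\sum_if_i\le f$.

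From \eqref{eq-rules} and (D1), we obtain, for any $i$, $j$, and $k$,
$$
M_\F f_i\ge\E_{\tau_j}\left(f\one_{G_j}\one_{D_{i,j,k}}\right)
=a_j\one_{D_{i,j,k}}\ge2^k\one_{D_{i,j,k}}.
$$
Taking the supremum over $j$ and $k$ gives $v_i\le M_\F f_i$. This proves (i).

In the same way, now using \eqref{eq-sparse},
$$
M_\F h_i\ge2^k\one_{D_{i,j,k}}\E_{\tau_j}\one_{G_j}\ge\eta2^k\one_{D_{i,j,k}},
$$
and so $v_i\le\eta^{-1}M_\F h_i$. Finally, by (D3), at any point at most one term of the triple
sum $\sum_{i\ge n}h_i$ is non-zero. If this term has indices $(i,j,k)$, then its value is
$2^k\le v_i\le v_n$ by \eqref{eq-vi}. This proves (ii), and with it Lemma \ref{lem-generations}.
\end{proof}

We now take norms and obtain the exponential decay of the generations.

\begin{proposition}\label{prop-decay}
Let $X$ be a Banach function space on $\Omega$ having a lower $q$-estimate with constant
$\kappa$. Suppose that $K\in[1,\infty)$ and $\|M_\F h\|_X\le K\|h\|_X$ for any $h\in X$. Then,
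for any $\eta$-sparse sequence $\{\tau_j\}_j$, any non-negative $f\in X$, and any $n\in\Z_+$,
\begin{equation}\label{eq-decay}
\|v_n\|_X\le\kappa K\left[1-\left(\frac\eta{\kappa K}\right)^q\right]^{\frac nq}\|f\|_X
\end{equation}
and
\begin{equation}\label{eq-adjoint}
\left\|\sum_{j=0}^N\E_{\tau_j}\left(f\one_{G_j}\right)\right\|_X
\le16\,q\,\eta^{1-q}(\kappa K)^q\|f\|_X.
\end{equation}
\end{proposition}

\begin{proof}
Since $v_i\le M_\F f\in X$, the numbers $b_i:=\|v_i\|_X$ are finite. By Lemma
\ref{lem-generations}(i) and \eqref{eq-lower},
\begin{equation}\label{eq-summable}
\sum_{i}b_i^q\le K^q\sum_i\|f_i\|_X^q\le(\kappa K)^q\|f\|_X^q.
\end{equation}
By Lemma \ref{lem-generations}(ii) and \eqref{eq-lower}, for any $n\in\Z_+$,
$$
\sum_{i\ge n}b_i^q\le\left(\frac K\eta\right)^q\sum_{i\ge n}\|h_i\|_X^q
\le\left(\frac{\kappa K}\eta\right)^q\left\|\sum_{i\ge n}h_i\right\|_X^q
\le\left(\frac{\kappa K}\eta\right)^qb_n^q.
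$$
Thus Lemma \ref{lem-datko} applies with $A:=(\kappa K/\eta)^q$. Its first conclusion and
\eqref{eq-summable} give \eqref{eq-decay}. From \eqref{eq-sum-aj}, \eqref{eq-datko}, and
\eqref{eq-summable}, we get
$$
\left\|\sum_ja_j\right\|_X\le4\sum_ib_i
\le16\,q\left(\frac{\kappa K}\eta\right)^{q-1}\kappa K\|f\|_X,
$$
which is \eqref{eq-adjoint}. Proposition \ref{prop-decay} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-doob}]
Let $K:=\|M_\F\|_{X\to X}$. If $e\in X$ is strictly positive, then $h:=\E_0e$ is a non-zero
element of $X$ with $M_\F h\ge h$. Hence $K\ge1$.

Let $f\in X$ and $g\in X'$ be non-negative, and let $m$ be a positive integer. We apply Lemma
\ref{lem-principal} to the finite filtration $\{\F_n\}_{|n|\le m}$, suitably relabelled, to
$g^{(m)}:=\min\{g,m\}$, and to $\lambda:=2q$. The resulting sequence $\{\tau_j\}_j$ is
$\eta$-sparse with $\eta=1-\frac1{2q}$. By Bernoulli's inequality, $\eta^q\ge\frac12$, and so
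$\eta^{1-q}\le2$. Using \eqref{eq-principal}, \eqref{eq-symmetric}, and \eqref{eq-adjoint} in
this order, we find that
\begin{align*}
\int_\Omega f\max_{|n|\le m}\E_ng^{(m)}\,d\mu
&\le2q\sum_j\int_\Omega f\one_{G_j}\E_{\tau_j}g^{(m)}\,d\mu
=2q\int_\Omega g^{(m)}\sum_j\E_{\tau_j}\left(f\one_{G_j}\right)d\mu\\
&\le2q\,\|g\|_{X'}\left\|\sum_j\E_{\tau_j}\left(f\one_{G_j}\right)\right\|_X
\le64\,q^2(\kappa K)^q\|f\|_X\|g\|_{X'}.
\end{align*}
As $m\to\infty$, the left-hand side increases to $\int_\Omega fM_\F g\,d\mu$. Taking the
supremum over $\|f\|_X\le1$ gives \eqref{eq-doob}. Theorem \ref{thm-doob} is proved.
\end{proof}

\begin{remark}
Take $X=L^q$ with $q\ge2$. Then $\kappa=1$ and $\|M_\F\|_{X\to X}^q\le(q')^q\le4$, while the
best constant in Doob's inequality on $L^{q'}$ is $q$. So the factor $q^2$ in \eqref{eq-doob}
cannot be replaced by $o(q)$. We do not know whether it can be replaced by a multiple of $q$.
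\end{remark}

\subsection{Proofs of Theorem \ref{thm-main} and Corollary \ref{cor-main}}\label{sub-main}

For later use, we allow a parameter. Let $(S,\nu)$ be a $\sigma$-finite measure space. For a
function $f$ on $\R^d\times S$, we define $Mf$ by applying \eqref{eq-M} to $f(\cdot,s)$ for each
$s\in S$. It suffices to use cubes with rational vertices, so $Mf$ is measurable.

\begin{proposition}\label{prop-fibered}
Let $X$ be a Banach function space on $\R^d\times S$ having a lower $q$-estimate with constant
$\kappa$. If $M$ is bounded on $X$, then \eqref{eq-main} holds.
\end{proposition}

\begin{proof}
For $\alpha\in\{0,\frac13\}^d$, consider the dyadic system
$$
\mathscr D^\alpha:=\left\{2^{-n}\left([0,1)^d+z+(-1)^n\alpha\right):\ n\in\Z,\ z\in\Z^d\right\}.
$$
Any cube $Q$ is contained in a cube of one of these $2^d$ systems whose side length is at most
six times that of $Q$ (see \cite{hp13}). Let $\F_n^\alpha$ be the product of the $\sigma$-algebra
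generated by the cubes of $\mathscr D^\alpha$ of side length $2^{-n}$ and the $\sigma$-algebra of
$S$. Then $\F^\alpha$ is a filtration, and its conditional expectations are the averages over
these cubes in the first variable. Hence
$$
M_{\F^\alpha}f\le Mf\le6^d\sum_\alpha M_{\F^\alpha}f.
$$
By the first inequality, Theorem \ref{thm-doob} applies to each $\F^\alpha$. The second then
gives \eqref{eq-main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Estimate \eqref{eq-main} is Proposition \ref{prop-fibered} with $S$ a single point.

To prove the optimality, we use the power weights of Buckley \cite{bu93}. Let $q\in(1,\infty)$,
$\delta\in(0,1)$, $w(x):=|x|^{-d(1-\delta)}$, and $X:=L^q(w)$. This space has a lower
$q$-estimate with constant $1$, and $X'=L^{q'}(w^{1-q'})$. The implicit constants below depend
only on $d$ and $q$.

Let $Q\ni x$ have side length $\ell$. If $2\sqrt d\,\ell\le|x|$, then $w\le2^dw(x)$ on $Q$.
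Otherwise, $Q\subset\{|y|\le3\sqrt d\,\ell\}$, and the average of $w$ over $Q$ is
$\lesssim\delta^{-1}\ell^{-d(1-\delta)}\lesssim\delta^{-1}w(x)$. Thus $Mw\lesssim\delta^{-1}w$.
The Fefferman--Stein inequality $\int(Mf)^qw\lesssim\int|f|^qMw$ of \cite{fs71} now gives
$$
\|M\|_{X\to X}\lesssim\delta^{-\frac1q}.
$$
On the other hand, $g:=w\one_{\{|x|<1\}}$ belongs to $X'$. For $0<|x|<1$, averaging over the cube
with center $0$ and side length $3|x|$ shows that $Mg(x)\gtrsim\delta^{-1}g(x)$. Hence
$\|M\|_{X'\to X'}\gtrsim\delta^{-1}$. Letting $\delta\to0$, we see that \eqref{eq-main} fails
with any exponent smaller than $q$. Theorem \ref{thm-main} is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
One implication is Theorem \ref{thm-main}. For the other, let $\kappa$ be the constant in the
upper $r$-estimate of $X$, and let $g_i\in X'$ be finitely many disjointly supported functions.
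For any $c_i\ge0$ and any $f_i$ supported in the support of $g_i$ with $\|f_i\|_X\le1$,
$$
\sum_ic_i\int_{\R^d}|f_ig_i|\le\left\|\sum_ic_if_i\right\|_X\left\|\sum_ig_i\right\|_{X'}
\le\kappa\left(\sum_ic_i^r\right)^{\frac1r}\left\|\sum_ig_i\right\|_{X'}.
$$
Taking suprema over the $f_i$ and the $c_i$ shows that $X'$ has a lower $r'$-estimate. It remains
to apply Theorem \ref{thm-main} to $X'$ and to use $X''=X$.
\end{proof}

\begin{remark}
On a space of homogeneous type, Hyt\"onen and Kairema \cite{hk12} constructed finitely many
dyadic systems such that the Hardy--Littlewood maximal function is pointwise comparable to the
sum of the dyadic ones. The proof of Proposition \ref{prop-fibered} therefore gives
$\|M\|_{X'\to X'}\le(C\kappa\|M\|_{X\to X})^q$ in that setting, where $C$ depends only on the
underlying space.
\end{remark}

The next example, which is of a kind familiar from the theory of Boyd indices, shows that a
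uniform hypothesis such as \eqref{eq-lower} is needed.

\begin{example}\label{exam-reflexive}
Let $X$ be the Banach function space on $\R$ with the norm
$$
\|f\|_X:=\left[\sum_{n\ge2}4^{-n}\|f\|_{L^n(\R)}^2\right]^{\frac12}.
$$
Then $X$ is reflexive and $M$ is bounded on $X$, but $M$ is not bounded on $X'$.
\end{example}

\begin{proof}
The space $X$ is a closed subspace of an $\ell^2$-sum of reflexive spaces, and the norms of $M$
on $L^n(\R)$, $n\ge2$, are uniformly bounded. This gives the first two claims. For any
$t\in(0,\infty)$ and $g\ge0$,
$$
\int_0^tg(x)\log\frac tx\,dx=\int_0^t\frac1y\int_0^yg(x)\,dx\,dy\le\int_0^tMg(y)\,dy.
$$
If $M$ were bounded on $X'$, we would get
$\|\one_{(0,t)}\log(t/\cdot)\|_X\lesssim\|\one_{(0,t)}\|_X$ uniformly in $t$. The $L^n$ norms of
these two functions are $(n!\,t)^{1/n}\ge(n/e)t^{1/n}$ and $t^{1/n}$. Thus, with
$c_n(t):=4^{-n}t^{2/n}$, we would have $\sum_nn^2c_n(t)\lesssim\sum_nc_n(t)$. This is impossible,
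because $\sum_{2\le n\le m}c_n(t)=o(c_{m+1}(t))$ as $t\to0$ for any fixed $m$.
\end{proof}

\section{The Hardy--Littlewood Property and the UMD Property}\label{sec:umd}

In this section, we prove Theorem \ref{thm-umd}. For a weight $w$ on $\R^d$, let
$$
[w]_{A_2}:=\sup_Q\left(\frac1{|Q|}\int_Qw\right)\left(\frac1{|Q|}\int_Qw^{-1}\right).
$$
We use the following known form of Rubio de Francia extrapolation (see \cite{cmp11,rf86}). Its
proof is short, and we recall it in order to keep track of the parameter and of the constant.

\begin{lemma}\label{lem-extrapolation}
Let $X$ be a Banach function space on $\R^d\times S$ such that $K:=\|M\|_{X\to X}$ and
$K':=\|M\|_{X'\to X'}$ are finite. Let $F,f\ge0$ be measurable and $B\in(0,\infty)$. Suppose
that, for almost every $s\in S$ and for any weight $w$ with $[w]_{A_2}<\infty$,
\begin{equation}\label{eq-A2}
\|F(\cdot,s)\|_{L^2(w)}\le B[w]_{A_2}\|f(\cdot,s)\|_{L^2(w)}.
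\end{equation}
Then $\|F\|_X\le16BKK'\|f\|_X$.
\end{lemma}

\begin{proof}
We may assume that $f\in X$. Let $0\le g\in X'$. Choose strictly positive $\widetilde f\in X$
and $\widetilde g\in X'$ with $\widetilde f\ge f$ and $\widetilde g\ge g$, and put
$$
u:=\sum_{m\in\Z_+}\frac{M^m\widetilde f}{(2K)^m},\qquad
v:=\sum_{m\in\Z_+}\frac{M^m\widetilde g}{(2K')^m},
$$
where $M^m$ is the $m$-th iterate of $M$. Then $u\ge f$, $v\ge g$,
$\|u\|_X\le2\|\widetilde f\|_X$, $\|v\|_{X'}\le2\|\widetilde g\|_{X'}$, $Mu\le2Ku$, and
$Mv\le2K'v$. For almost every $s$, the average of $u(\cdot,s)$ over any cube is thus at most
$2K$ times its essential infimum there, and similarly for $v$. Hence $w:=v/u$ satisfies
$[w(\cdot,s)]_{A_2}\le4KK'$. By the Cauchy--Schwarz inequality and \eqref{eq-A2}, with all
integrals taken over $\R^d\times S$,
$$
\int Fg\le\left(\int F^2w\right)^{\frac12}\left(\int uv\right)^{\frac12}
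\le4BKK'\left(\int f^2w\right)^{\frac12}\left(\int uv\right)^{\frac12}\le4BKK'\int uv.
$$
The last integral is at most $4\|\widetilde f\|_X\|\widetilde g\|_{X'}$. The norms of
$\widetilde f$ and $\widetilde g$ can be taken arbitrarily close to those of $f$ and $g$. Since
$X''=X$, the lemma follows.
\end{proof}

We also need the $A_2$ theorem of Hyt\"onen \cite{hy12}: any Calder\'on--Zygmund operator $T$,
in particular the Hilbert transform $H$, satisfies
\begin{equation}\label{eq-hytonen}
\|T\phi\|_{L^2(w)}\le C_T[w]_{A_2}\|\phi\|_{L^2(w)}
\end{equation}
for any bounded compactly supported $\phi$ and any weight $w$ with $[w]_{A_2}<\infty$.

\begin{proof}[Proof of Theorem \ref{thm-umd}]
(i) $\Longrightarrow$ (ii). This implication is known. UMD spaces have finite cotype
(see \cite{hnvw}), and $M$ is bounded on $L^p(\R;Y)$ for any UMD Banach function space $Y$ by
\cite{bo84,rf86}.

(ii) $\Longrightarrow$ (iii). The norm of a sum of disjointly supported functions does not change
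when their signs are changed. So cotype $q$ implies a lower $q$-estimate.

(iii) $\Longrightarrow$ (i). Increasing $q$ if necessary, we may assume that $q\ge p$. Let
$\kappa$ be the constant in the lower $q$-estimate of $Y$, and let $X:=L^p[Y]$. If the functions
$f_i\in X$ are disjointly supported, then so are the $f_i(x,\cdot)$ for almost every $x$. By
Minkowski's inequality,
$$
\left(\sum_i\|f_i\|_X^q\right)^{\frac1q}
\le\left[\int_\R\left(\sum_i\|f_i(x,\cdot)\|_Y^q\right)^{\frac pq}dx\right]^{\frac1p}
\le\kappa\left\|\sum_if_i\right\|_X.
$$
Thus Proposition \ref{prop-fibered} shows that $M$ is bounded on $X'$.

Let $f(x,s):=\sum_l\phi_l(x)y_l(s)$ be a finite sum with $\phi_l\in C_c^\infty(\R)$ and
$y_l\in Y$, and let $Hf(x,s):=\sum_lH\phi_l(x)y_l(s)$. By \eqref{eq-hytonen}, Lemma
\ref{lem-extrapolation} applies to the pair $(|Hf|,|f|)$. Together with \eqref{eq-main}, it gives
$$
\|Hf\|_{L^p(\R;Y)}\le Cq^2\kappa^q\|M\|_{X\to X}^{q+1}\|f\|_{L^p(\R;Y)}
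$$
with an absolute constant $C$. Such functions $f$ are dense in $L^p(\R;Y)$, so the Hilbert
transform is bounded on this space. By a theorem of Bourgain \cite{bo83}, this implies that $Y$
has the UMD property. Theorem \ref{thm-umd} is proved.
\end{proof}

\begin{remark}
Neither condition in Theorem \ref{thm-umd}(ii) can be dropped. The operator $M$ is bounded on
$L^p[\ell^\infty]$, and Bourgain \cite{bo83} constructed a superreflexive lattice without the UMD
property. For a superreflexive Banach function space without the UMD property, the criterion of
\cite{bo84,rf86} says that the space or its dual fails the Hardy--Littlewood property.
Theorem \ref{thm-umd} shows that both fail it.
\end{remark}

\section{Applications}\label{sec:app}

In this section, we derive three groups of inequalities, each from a single maximal inequality on
$X$. Throughout, $X$ is a Banach function space having a lower $q$-estimate with constant
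$\kappa$.

\subsection{Vector-Valued Inequalities and Singular Integrals}

The conclusions of the next theorem are well known when $M$ is assumed to be bounded on both $X$
and $X'$. The new point is that no assumption on $X'$ is made.

\begin{theorem}\label{thm-cz}
Suppose that $X$ is defined on $\R^d$ and that $K:=\|M\|_{X\to X}<\infty$.
\begin{itemize}
\item[{\rm(i)}] For any $r\in(1,\infty)$ and any sequence $\{f_j\}_j$ of measurable functions,
$$
\left\|\left[\sum_j(Mf_j)^r\right]^{\frac1r}\right\|_X
\le C_{d,r}\,q^2\kappa^qK^{q+1}\left\|\left(\sum_j|f_j|^r\right)^{\frac1r}\right\|_X.
$$
\item[{\rm(ii)}] For any Calder\'on--Zygmund operator $T$ and any bounded compactly supported
$f\in X$,
$$
\|Tf\|_X\le C_{d,T}\,q^2\kappa^qK^{q+1}\|f\|_X.
$$
\end{itemize}
\end{theorem}

\begin{proof}
By \cite{cmp12}, the pair $([\sum_j(Mf_j)^r]^{1/r},(\sum_j|f_j|^r)^{1/r})$ satisfies
\eqref{eq-A2} with a constant $B$ depending only on $d$ and $r$. By \eqref{eq-hytonen}, the pair
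$(|Tf|,|f|)$ satisfies it with $B=C_T$. Both claims now follow from Lemma
\ref{lem-extrapolation} and Theorem \ref{thm-main}.
\end{proof}

\subsection{The Strong Maximal Operator}

The \emph{strong maximal operator} $M_{\rm str}$ is defined as in \eqref{eq-M}, with cubes
replaced by products of $d$ bounded intervals.

\begin{theorem}\label{thm-strong}
Suppose that $X$ is defined on $\R^d$ and that $M_{\rm str}$ is bounded on $X$. Then
$$
\|M_{\rm str}\|_{X'\to X'}\le\left[768\,q^2\left(\kappa\|M_{\rm str}\|_{X\to X}\right)^q\right]^d.
$$
\end{theorem}

\begin{proof}
Let $M_l$ be the one-dimensional maximal operator in the $l$-th variable. Any $f\in X$ is locally
integrable, because $M_{\rm str}f$ is finite almost everywhere. For each interval $I$ with
rational endpoints, apply the Lebesgue differentiation theorem to the average of $|f|$ over $I$ in
the $l$-th variable, as a function of the other variables. This shows that
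$M_lf\le M_{\rm str}f$ almost everywhere. By Proposition \ref{prop-fibered} on
$\R\times\R^{d-1}$,
$$
\|M_l\|_{X'\to X'}\le768\,q^2\left(\kappa\|M_{\rm str}\|_{X\to X}\right)^q.
$$
Since $M_{\rm str}g\le M_1\cdots M_dg$ by Tonelli's theorem, the claim follows.
\end{proof}

\subsection{Dual Doob and Stein Inequalities}

The case $r=1$ of our last theorem is the dual Doob inequality, and the case $r=2$ is Stein's
inequality.

\begin{theorem}\label{thm-stein}
Let $\F$ be a filtration on $\Omega$, and suppose that $K:=\|M_\F\|_{X\to X}<\infty$. Then, for
any $r\in[1,\infty)$ and any non-negative measurable functions $f_n$,
$$
\left\|\left[\sum_{n\in\Z}(\E_nf_n)^r\right]^{\frac1r}\right\|_X
\le\left(64\,q^2\kappa^q\right)^{\frac1r}K^{1+\frac{q-1}r}
\left\|\left(\sum_{n\in\Z}f_n^r\right)^{\frac1r}\right\|_X.
$$
\end{theorem}

\begin{proof}
Let $K':=64q^2(\kappa K)^q$. For any non-negative $g\in X'$, Theorem \ref{thm-doob} gives
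$$
\int_\Omega g\sum_n\E_nf_n\,d\mu=\sum_n\int_\Omega f_n\E_ng\,d\mu
\le K'\|g\|_{X'}\left\|\sum_nf_n\right\|_X.
$$
Since $X''=X$, this is the case $r=1$.

Now let $r>1$. We may assume that $F:=(\sum_nf_n^r)^{1/r}\in X$. Put $\phi_n:=f_n^rF^{1-r}$ where
$F>0$ and $\phi_n:=0$ elsewhere. Then $\sum_n\phi_n=F$ and $f_n=F^{1-1/r}\phi_n^{1/r}$. By the
conditional H\"older inequality,
$$
\left[\sum_n(\E_nf_n)^r\right]^{\frac1r}
\le(M_\F F)^{1-\frac1r}\left(\sum_n\E_n\phi_n\right)^{\frac1r}.
$$
Recall that $\|a^{1-\theta}b^\theta\|_X\le\|a\|_X^{1-\theta}\|b\|_X^\theta$ for any $a,b\ge0$ and
$\theta\in(0,1)$. By this and the case $r=1$, the norm of the right-hand side is at most
$K^{1-1/r}(K')^{1/r}\|F\|_X$. Theorem \ref{thm-stein} is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bo83} J. Bourgain, Some remarks on Banach spaces in which martingale difference
sequences are unconditional, Ark. Mat. 21 (1983), 163--168.

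\bibitem{bo84} J. Bourgain, Extension of a result of Benedek, Calder\'on and Panzone,
Ark. Mat. 22 (1984), 91--95.

\bibitem{bu93} S. M. Buckley, Estimates for operator norms on weighted spaces and reverse Jensen
inequalities, Trans. Amer. Math. Soc. 340 (1993), 253--272.

\bibitem{cmp11} D. Cruz-Uribe, J. M. Martell and C. P\'erez, Weights, Extrapolation and the
Theory of Rubio de Francia, Birkh\"auser, Basel, 2011.

\bibitem{cmp12} D. Cruz-Uribe, J. M. Martell and C. P\'erez, Sharp weighted estimates for
classical operators, Adv. Math. 229 (2012), 408--441.

\bibitem{da70} R. Datko, Extending a theorem of A. M. Liapunov to Hilbert space,
J. Math. Anal. Appl. 32 (1970), 610--616.

\bibitem{di05} L. Diening, Maximal function on Musielak--Orlicz spaces and generalized Lebesgue
spaces, Bull. Sci. Math. 129 (2005), 657--700.

\bibitem{dlr16} C. Domingo-Salazar, M. Lacey and G. Rey, Borderline weak-type estimates for
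singular integrals and square functions, Bull. Lond. Math. Soc. 48 (2016), 63--73.

\bibitem{fs71} C. Fefferman and E. M. Stein, Some maximal inequalities,
Amer. J. Math. 93 (1971), 107--115.

\bibitem{gmt93} J. Garc\'{\i}a-Cuerva, R. Mac\'{\i}as and J. L. Torrea, The Hardy--Littlewood
property of Banach lattices, Israel J. Math. 83 (1993), 177--201.

\bibitem{hy12} T. Hyt\"onen, The sharp weighted bound for general Calder\'on--Zygmund operators,
Ann. of Math. (2) 175 (2012), 1473--1506.

\bibitem{hk12} T. Hyt\"onen and A. Kairema, Systems of dyadic cubes in a doubling metric space,
Colloq. Math. 126 (2012), 1--33.

\bibitem{hnvw} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, Analysis in Banach Spaces,
Vols. I and II, Springer, Cham, 2016 and 2017.

\bibitem{hp13} T. Hyt\"onen and C. P\'erez, Sharp weighted bounds involving $A_\infty$,
Anal. PDE 6 (2013), 777--818.

\bibitem{ka20} A. Karlovich, Hardy--Littlewood maximal operator on reflexive variable Lebesgue
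spaces over spaces of homogeneous type, Studia Math. 254 (2020), 149--178.

\bibitem{le10} A. K. Lerner, Some remarks on the Fefferman--Stein inequality,
J. Anal. Math. 112 (2010), 329--349.

\bibitem{le17} A. K. Lerner, On a dual property of the maximal operator on weighted variable
$L^p$ spaces, Contemp. Math. 693 (2017), 283--300.

\bibitem{le24} A. K. Lerner, A note on the maximal operator on Banach function spaces,
arXiv preprint, 2024.

\bibitem{lt79} J. Lindenstrauss and L. Tzafriri, Classical Banach Spaces II: Function Spaces,
Springer, Berlin, 1979.

\bibitem{ln24a} E. Lorist and Z. Nieraeth, Banach function spaces done right,
Indag. Math. 35 (2024), 247--268.

\bibitem{ln24b} E. Lorist and Z. Nieraeth, Extrapolation of compactness on Banach function
spaces, J. Fourier Anal. Appl. 30 (2024), Paper No. 30.

\bibitem{mu72} B. Muckenhoupt, Weighted norm inequalities for the Hardy maximal function,
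Trans. Amer. Math. Soc. 165 (1972), 207--226.

\bibitem{ni24} Z. Nieraeth, The Muckenhoupt condition, arXiv preprint, 2024.

\bibitem{rf86} J. L. Rubio de Francia, Martingale and integral transforms of Banach space valued
functions, in: Probability and Banach Spaces (Zaragoza, 1985), Lecture Notes in Math. 1221,
Springer, Berlin, 1986, 195--222.

\bibitem{ru14} D. V. Rutsky, $A_1$-regularity and boundedness of Calder\'on--Zygmund operators,
Studia Math. 221 (2014), 231--247.

\bibitem{tt13} H. Tanaka and Y. Terasawa, Positive operators and maximal operators in a filtered
measure space, J. Funct. Anal. 264 (2013), 920--946.

\bibitem{yyz26} D. Yang, W. Yuan and M. Zhang, Hardy--Littlewood maximal operator and two-layer
Muckenhoupt weights on infinite rooted $k$-ary trees, arXiv:2609.12844, 2026.

\end{thebibliography}

\end{document}
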